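\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\bC}{\mathbb C}
\newcommand{\bN}{\mathbb N}
\newcommand{\bR}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
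\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fh}{\mathfrak h}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\ovt}{\mathbin{\overline{\otimes}}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Span}{span}

\begin{document}

\title{Ultrastrong solidity for all free Araki--Woods factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By studying Hankel operators on the full Fock space, we show that every free Araki--Woods factor is ultrastrongly solid, even with respect to stable normalizers. Hayes, Jekel, Kunnawalkam Elayavalli and Nelson proved this under a hypothesis on the continuous core which forces the underlying representation of $\bR$ to be absolutely continuous up to one dimension. Our proof uses neither free entropy nor random matrices.
\end{abstract}

\maketitle

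\section*{Introduction}

Much of the structure theory of the free group factors concerns how little can be generated from an amenable subalgebra. Voiculescu showed that these factors have no Cartan subalgebra \cite{Vo96}, Ozawa that they are solid \cite{Oz04} and ultrasolid \cite{Oz10}, and Ozawa--Popa that they are strongly solid \cite{OP10}. Their type $\mathrm{III}$ counterparts are Shlyakhtenko's free Araki--Woods factors $\Gamma(U)''$, associated with orthogonal representations $U$ of $\bR$ \cite{Sh97}. For arbitrary $U$, ultrasolidity is due to Houdayer--Raum \cite{HR15} and strong solidity to Boutonnet--Houdayer--Vaes \cite{BHV18}. Recently, Kumar--Wirth obtained relative versions of the former \cite{KW26}, and Isono extended the latter to all $q$-Araki--Woods factors \cite{Is26}.

Hayes, Jekel, Kunnawalkam Elayavalli and Nelson \cite{HJKEN} introduced a common strengthening of these two properties, in which the amenable subalgebra is allowed to lie in the Ocneanu ultrapower. A $\sigma$-finite von Neumann algebra $M$ is \textbf{ultrastrongly solid} if the following holds for every cofinal ultrafilter $\omega$ on a directed set: whenever $Q\leq M^\omega$ is diffuse, amenable and with expectation, each $N\leq \cN_{M^\omega}(Q)''\cap M$ with expectation in $M$ is amenable. Their first main theorem says that $M$ is ultrastrongly solid provided that its continuous core has amenable Pinsker algebras. They verify this hypothesis through the random matrix solution of the Peterson--Thom conjecture \cite{Ha22,BC22,BoC23}. It holds for $\Gamma(U)''$ when $U$ is separable with absolutely continuous spectrum, or cyclic with spectral measure absolutely continuous with respect to Lebesgue measure plus $\delta_0$.

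The hypothesis fails as soon as the singular part of $U$ has dimension at least two (see Proposition~\ref{prop:anticoarse}). This excludes every nontrivial almost periodic $U$, and so every free Araki--Woods factor of type $\mathrm{III}_\lambda$ with $\lambda<1$. It also excludes every $U$ with a singular continuous component. We show that no restriction on $U$ is needed. The result holds for the stable normalizer of \cite{BHV18},
\[
 s\cN_M(Q)=\{x\in M: xQx^*\subseteq Q \text{ and } x^*Qx\subseteq Q\}\supseteq\cN_M(Q).
\]

\begin{introthm}\label{thm:main}
Let $U$ be any strongly continuous orthogonal representation of $\bR$, let $M=\Gamma(U)''$, and let $\omega$ be a cofinal ultrafilter on a directed set. If $Q\leq M^\omega$ is diffuse, amenable and with expectation, then every $N\leq s\cN_{M^\omega}(Q)''\cap M$ with expectation in $M$ is amenable. In particular, all free Araki--Woods factors are ultrastrongly solid.
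\end{introthm}

As pointed out in \cite{HJKEN}, the known proofs of ultrastrong solidity relied on random matrices even for the free group factors (see \cite{HJKE}). Our argument is independent of those proofs, and of the solidity theorems quoted above.

We work with the nuclear $C^*$-algebra $\cT$ generated by the creation operators and the unitaries which implement the modular group in the core $\widetilde M$. It has a dense $*$-subalgebra $\cT_0$ of polynomials, and it contains a weakly dense $C^*$-subalgebra $\cS$ of $\widetilde M$ (see Section~\ref{sec:fock}). Theorem~\ref{thm:main} follows by a fixed point argument from the next estimate. Here $\widetilde\cM$ is the core of $\cM=M^\omega$, and $\rho$ is its right action on its standard Hilbert space $\cK$.

\begin{introthm}\label{thm:domination}
Let $\psi$ be a faithful normal state on $\cM$, and let $Q\leq\cM$ be diffuse, amenable and $\sigma^\psi$-invariant, with separable predual. Put $\widetilde P=\cN_\cM(Q)''\rtimes_{\sigma^\psi}\bR\leq\widetilde\cM$. There are a unital completely positive map $E_0\colon\cT\to B(\cK)$, restricting to the left action on $\cS$, and a sesquilinear map $\Theta\colon\cT_0\times\cT_0\to B(\cK)$ such that
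\[
 \rho(x)^*E_0(T^*T)\rho(x)\leq\Theta(T,T)\leq 18\|T\|^2
\]
for all $T\in\cT_0$ and all contractions $x\in\widetilde P$.
\end{introthm}

The difficulty in Theorem~\ref{thm:domination} is that $x$ is a linear combination of arbitrarily many normalizing unitaries. Our guide is the fact that $n$ geodesics issuing from a vertex of a tree have at most $n$ branch points, however long they are. Geodesics are replaced by Hankel operators on the Fock space. Their branching is measured by a defect operator, whose Hilbert--Schmidt norm we bound independently of word length (Proposition~\ref{prop:defect}). The amenability of $Q$ lets us make this defect asymptotically invariant under a weakly null sequence of unitaries, so that it vanishes. The Borchers--Arveson theorem then produces a factorization which survives linear combinations (Proposition~\ref{prop:factor}).

Several ideas are borrowed. Proposition~\ref{prop:defect} is a quantitative form of the resolvent argument in Petz's theory of sufficiency \cite{Pe86}; see \cite{CV20} for related stability estimates. The Toeplitz algebra is the nuclear algebra used in proofs of condition (AO), as in \cite[Appendix C]{HI17}. Obtaining amenability from an invariant state on a boundary follows Adams \cite{Ad94}, Ozawa \cite{Oz04} and Boutonnet--Carderi \cite{BCa15}.

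The second main theorem of \cite{HJKEN} treats further weakenings of the normalizer, under the same hypothesis on the core. Its assertion about dynamical anticoarse spaces is false for general $U$, as we record in Proposition~\ref{prop:anticoarse}. We do not decide whether its assertions about one-sided quasi-normalizers, wq-normalizers and iterated normalizers hold for all $U$, nor whether every $\Gamma(U)''$ has the Peterson--Thom property.

\tableofcontents

\section{Preliminaries}

We write $N\leq M$ for a unital inclusion of von Neumann algebras. It is \emph{with expectation} if there is a faithful normal conditional expectation onto $N$. By Takesaki's theorem, there is one preserving a given faithful normal state $\psi$ exactly when $N$ is $\sigma^\psi$-invariant. We use ``amenable'' and ``injective'' interchangeably.

\subsection{Back to the core}

Let $\varphi$ be a faithful normal state on $M$, with cyclic vector $\Omega$ and Tomita operator $S=J\Delta^{1/2}$. The core $\widetilde M=M\rtimes_{\sigma^\varphi}\bR$ acts standardly on $L^2(\bR)\otimes L^2(M)$. Its left action and its right action $\rho$ are given, for $x\in M$, by
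\begin{equation}\label{eq:actions}
\begin{aligned}
 (x\eta)(r)&=\sigma^\varphi_{-r}(x)\eta(r), &\qquad (\lambda_\varphi(t)\eta)(r)&=\eta(r-t),\\
 (\rho(x)\eta)(r)&=Jx^*J\eta(r), & (\rho(\lambda_\varphi(t))\eta)(r)&=\Delta^{-it}\eta(r-t).
\end{aligned}
\end{equation}
Write $\lambda_\varphi(t)=D_\varphi^{it}$ and $L_\varphi(\bR)=\lambda_\varphi(\bR)''$. The canonical trace is $\tau=\widetilde\varphi(D_\varphi^{-1}\,\cdot\,)$, where $\widetilde\varphi$ is the dual weight, and $\|x\|_2=\tau(x^*x)^{1/2}$. Let $p$ be the projection onto $L^2(\bR)\otimes\Omega$, and let $\cE$ be the $\tau$-preserving expectation onto $L_\varphi(\bR)$. Then
\begin{equation}\label{eq:vacuum}
 p\rho(x)^*\rho(x)p=\cE(xx^*)p,\qquad x\in\widetilde M.
\end{equation}

For another faithful normal state $\psi$, put $\lambda_\psi(t)=D_\psi^{it}=(D\psi:D\varphi)_t\lambda_\varphi(t)$. This identifies $M\rtimes_{\sigma^\psi}\bR$ with $\widetilde M$ and preserves the canonical traces. In particular $\|k(D_\psi)\|_2<\infty$ for $k\in C_c(0,\infty)$. If $N\leq M$ is $\sigma^\psi$-invariant, then $N$ and $\lambda_\psi(\bR)$ generate a copy of $N\rtimes_{\sigma^\psi}\bR$. See \cite{Ta03} for these facts.

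\subsection{Creation stories}\label{sec:fock}

From now on $M=\Gamma(U)''$, $\varphi$ is the free quasi-free state, $\lambda=\lambda_\varphi$ and $D=D_\varphi$. We recall the following from \cite{Sh97}. The space $L^2(M)$ is the full Fock space $\cF=\bC\Omega\oplus\bigoplus_{j\geq1}\fh^{\otimes j}$. The operators $J$ and $\Delta^{it}$ preserve $\fh$, and $\Delta^{it}$ is the second quantization of its restriction to $\fh$, which is equivalent to the complexification of $U_{-t}$. Let $\fh_0\subseteq\fh$ consist of the vectors with compact spectral support for $\log\Delta$. It is invariant under $J$, $S$ and all powers of $\Delta$. The algebra $M$ is generated by the operators $\ell(\zeta)+\ell(S\zeta)^*$ for $\zeta\in\fh_0$, where $\ell(\zeta)$ is the left creation operator.

Put $\cL=L^2(\bR)\otimes\cF$, and define $(L(\zeta)\eta)(r)=\ell(\Delta^{-ir}\zeta)\eta(r)$ for $\zeta\in\fh$. Then
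\[
 L(\zeta')^*L(\zeta)=\langle\zeta,\zeta'\rangle,\qquad \lambda(t)L(\zeta)\lambda(t)^*=L(\Delta^{it}\zeta),
\]
and $L(\zeta)$ commutes with $\rho(\lambda(t))$. Let $\cT_0$ be the $*$-algebra generated by $L(\fh_0)$ and $\lambda(\bR)$. It is spanned by the monomials
\begin{equation}\label{eq:monomial}
 L(\zeta_1)\cdots L(\zeta_j)\,L(\zeta_1')^*\cdots L(\zeta_k')^*\,\lambda(t).
\end{equation}
Its norm closure $\cT$ is a quotient of the crossed product of a Cuntz--Toeplitz algebra by the discrete abelian group $\bR$, so it is nuclear. Let $\cS\subseteq\cT$ be the $C^*$-algebra generated by $\lambda(\bR)$ and the operators $L(\zeta)+L(S\zeta)^*$, $\zeta\in\fh_0$. Then $\cS''=\widetilde M$.

\subsection{Knowing our limits}\label{sec:limits}

Fix a cofinal ultrafilter $\omega$ on a directed set $I$. The Ocneanu ultrapower $\cM=M^\omega$ is the quotient $\cC_1/\mathcal I_\omega$. Here $\mathcal I_\omega\subseteq\ell^\infty(I,M)$ consists of the families tending $*$-strongly to zero along $\omega$, and $\cC_1$ is its two-sided multiplier algebra in $\ell^\infty(I,M)$. The state $\varphi^\omega$ is faithful and normal, and there is a $\varphi^\omega$-preserving expectation $\cE_M\colon\cM\to M$. Thus $\widetilde M\leq\widetilde\cM$, with the same $\lambda$ and with compatible traces.

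The map $(x_i)_i\mapsto(x_i\Omega)_i$ embeds $L^2(\cM)$ in the Hilbert space ultrapower $\cF_\omega$. On this subspace, the ultrapowers of $J$ and of $k(\Delta)$, for $k\in C_c(0,\infty)$, restrict to $J_{\varphi^\omega}$ and $k(\Delta_{\varphi^\omega})$. This is the modular theory of ultrapowers from \cite[Sections 3 and 4]{AH14}, together with the $\sigma^\varphi$-equicontinuity of the families in $\cC_1$ \cite{MT17}. We put $\cK=L^2(\bR)\otimes L^2(\cM)$.

We will use one elementary remark. The subspace $L^2(\bR)\otimes\cF_\omega$ of $\cL_\omega$ is invariant under $(X\otimes Y_i)_i$ for every $X\in B(L^2(\bR))$ and every bounded family $(Y_i)_i$. Approximating by step functions, we see that it is also invariant under each bounded norm-continuous field $\bR\to B(\cF)$, for instance $L(\zeta)$. The same holds for ultraproducts of amplifications of $\cF$.

A bounded sequence $(u_m)$ in a von Neumann algebra $Q$ is \emph{centralizing} if $\|u_m\theta-\theta u_m\|\to0$ for all $\theta\in Q_*$. Such sequences are preserved by adjoints and by automorphisms of $Q$.

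\begin{lem}\label{lem:central}
Let $Q$ and $\psi$ be as in Theorem~\ref{thm:domination}. Then $Q$ contains a centralizing sequence of unitaries which tends weakly to zero. Every centralizing sequence $(u_m)$ in $Q$ satisfies $[k(D_\psi),u_m]\to0$ $*$-strongly in $\widetilde\cM$, for all $k\in C_c(0,\infty)$.
\end{lem}

\begin{proof}
The algebra $Q$ is the direct sum of an algebra with diffuse center and countably many diffuse amenable factors. In the first summand take the powers of a central Haar unitary. By the classification of amenable factors \cite{Co76,Kr76,Ha87}, each other summand tensorially absorbs the hyperfinite $\mathrm{II}_1$ factor, and we take a weakly null central sequence of unitaries in that tensor factor. The direct sum of these sequences is as required.

If $(u_m)$ is centralizing in $Q$, then $\|u_m\psi-\psi u_m\|\to0$ in $Q_*$. Hence $\sigma_t^\psi(u_m)-u_m\to0$ $*$-strongly for each $t$, that is, $[\lambda_\psi(t),u_m]\to0$ $*$-strongly. Dominated convergence gives the same for $\int f(t)\lambda_\psi(t)\,dt$ with $f\in L^1(\bR)$. These operators approximate $k(D_\psi)$ in norm.
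\end{proof}

\section{Hankel operators}

Fix $n\geq1$, and let operators on $\cL$ act diagonally on $\cL^n$. The commutant of $\lambda(\bR)$ is
\[
 \cD=L(\bR)\ovt B(\cF^n),\qquad\text{and we put}\quad \tn{X}^2=(\tau\otimes\Tr)(X^*X)\quad\text{for } X\in\cD.
\]
The dual weight restricts to the Plancherel weight on $L(\bR)$. So if $1_{[0,1]}$ denotes the multiplication operator on $L^2(\bR)$, then
\begin{equation}\label{eq:plancherel}
 \tn{X}=\|D^{-1/2}X1_{[0,1]}\|_{\HS}\in[0,\infty].
\end{equation}
Call a unit vector $f\in L^2(\bR)$ \emph{admissible} if its Fourier transform is continuous and compactly supported, and let $e_f$ be the projection onto $f\otimes\cF^n$. The vector state of $f$ on $L(\bR)$ is dominated by a multiple of $\tau$. Hence there is a constant $C_f$, depending only on $f$, with
\begin{equation}\label{eq:cutoff}
 \|Xe_f\|_{\HS}\leq C_f\tn{X},\qquad X\in\cD.
\end{equation}

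\subsection{Subinvariant operators}

Choose an orthonormal basis $(\zeta_k)_k$ of $\fh$ inside $\fh_0$, and put
\[
 \gamma(X)=\sum_kL(\zeta_k)XL(\zeta_k)^*,\qquad X\in B(\cL^n).
\]
This $*$-endomorphism does not depend on the basis, so it preserves $\cD$. It satisfies $\gamma(1)=1-p$, $\gamma(X)L(\zeta)=L(\zeta)X$ and $L(\zeta)^*\gamma(X)=XL(\zeta)^*$. The projection onto the tensors of length $j$ is $\gamma^j(p)$.

\begin{defn}
A positive operator $A\in\cD$ is \textbf{subinvariant} if
\[
 L(\zeta)^*AL(\zeta)\leq\|S\zeta\|^2A\qquad\text{and}\qquad\tn{A^{1/2}\gamma(X)}\leq\tn{A^{1/2}X}
\]
for all $\zeta\in\fh_0$ and $X\in\cD$. Its \textbf{mass} is $\mu(A)=\tn{A^{1/2}p}^2$.
\end{defn}

Sums of subinvariant operators are subinvariant, and the mass is additive.

\begin{lem}\label{lem:hankel}
Let $b=[\rho(x_{ij})]_{i,j=1}^n$ with $x_{ij}\in\widetilde M$, and define its \textbf{Hankel operator} to be $H=b-\gamma(b)\in\cD$. For $\zeta\in\fh_0$ we have
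\begin{equation}\label{eq:hankel}
 [L(\zeta)^*,b]=L(\zeta)^*H,\qquad [L(\zeta),b]=-HL(\zeta),\qquad HL(\zeta)=L(S\zeta)^*H.
\end{equation}
Moreover, $H^*H$ is subinvariant with mass $\sum_{i,j}\|x_{ij}\|_2^2$.
\end{lem}

\begin{proof}
The first two identities follow from the properties of $\gamma$. They imply the third, because $b$ commutes with $L(\zeta)+L(S\zeta)^*\in\widetilde M$. The third gives $L(\zeta)^*H^*HL(\zeta)\leq\|S\zeta\|^2H^*H$. Since $Hp=bp$, the formula for the mass follows from \eqref{eq:vacuum}.

Analytic continuation of the covariance relation gives $D^{-1/2}L(\zeta)^*\supseteq L(\Delta^{1/2}\zeta)^*D^{-1/2}$ for $\zeta\in\fh_0$. Also $\Delta^{1/2}S=J$ on $\fh_0$. So whenever $H\eta$ is in the domain of $D^{-1/2}$,
\begin{equation}\label{eq:conserve}
 \sum_k\|D^{-1/2}HL(\zeta_k)\eta\|^2=\sum_k\|L(J\zeta_k)^*D^{-1/2}H\eta\|^2\leq\|D^{-1/2}H\eta\|^2.
\end{equation}
Let $(\eta_\alpha)$ be an orthonormal basis of $1_{[0,1]}\cL^n$. Then $(L(\zeta_k)\eta_\alpha)_{k,\alpha}$ is an orthonormal basis of $1_{[0,1]}(1-p)\cL^n$, and $\gamma(X)p=0$. By \eqref{eq:plancherel} and \eqref{eq:conserve},
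\[
 \tn{H\gamma(X)}^2=\sum_{k,\alpha}\|D^{-1/2}HL(\zeta_k)X\eta_\alpha\|^2\leq\sum_\alpha\|D^{-1/2}HX\eta_\alpha\|^2=\tn{HX}^2.\qedhere
\]
\end{proof}

\subsection{Counting branch points}

Let $F(s)=(1+e^s)^{-1}$, and let $g$ be the Schwartz function with
\[
 \int_\bR g(t)e^{its}\,dt=F(s-1)-F(s).
\]
The right side is nonzero and decays exponentially. So $g$ is real analytic, and nonzero almost everywhere. For operators $0\leq B\leq A$ and $L$ on a Hilbert space, and $a\in\bR$, define
\[
 W_a=\int_\bR e^{-ita}g(t)A^{it}B^{-it}\,dt,\qquad Z_a(A,B,L)=[L^*,W_a]B^{1/2}.
\]
Imaginary powers of a positive operator are taken to be zero on its kernel. We call $Z_a$ a \textbf{defect}. The following lemma will allow us to pass defects through strong limits and ultraproducts.

\begin{lem}\label{lem:poly}
Fix $a\in\bR$ and $C>0$. There are noncommutative polynomials $P_k$ such that $P_k(A,B,L^*)\to Z_a(A,B,L)$ in norm, uniformly over all triples with $0\leq B\leq A\leq C$, $\|L\|\leq C$ and $L^*BL\leq CB$.
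\end{lem}

\begin{proof}
Let $f_\varepsilon(s)=\min(s/\varepsilon,1)$. If $X\geq0$ and $yy^*\leq C'X$, then $\|(1-f_\varepsilon(X))y\|^2\leq C'\varepsilon$. With $X=B$ and $y=L^*B^{1/2}$, this lets us replace $B^{-it}L^*B^{1/2}$ by $B^{-it}f_\varepsilon(B)L^*B^{1/2}$ at a uniformly small cost. In both terms of the commutator, $A^{it}$ is now followed by an operator $y$ with $yy^*\leq C_\varepsilon B\leq C_\varepsilon A$. So we may replace $A^{it}$ by $A^{it}f_\delta(A)$ for small $\delta$. The functions $s^{it}f_\delta(s)$, $s^{-it}f_\varepsilon(s)$ and $s^{1/2-it}$ belong to $C[0,C]$ and depend norm-continuously on $t$. Now use Riemann sums and the Weierstrass theorem.
\end{proof}

\begin{prop}\label{prop:defect}
Let $B\leq A$ be subinvariant operators of finite mass. For all $a\in\bR$, $\zeta\in\fh_0$ and admissible $f$,
\[
 \|Z_a(A,B,L(\zeta))e_f\|_{\HS}\leq 3C_f\|\zeta\|\,\mu(B)^{1/2}.
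\]
\end{prop}

\begin{proof}
We first reduce to operators of finite trace. For $0<r<1$ put $Y_r=\sum_jr^j\gamma^j(p)$. Then $Y_rL(\zeta)=rL(\zeta)Y_r$ and $Y_r\gamma(X)=r\gamma(Y_rX)$. Hence $Y_rAY_r$ is subinvariant, has the same mass as $A$, and has trace
\[
 \sum_jr^{2j}\tn{A^{1/2}\gamma^j(p)}^2\leq\frac{\mu(A)}{1-r^2}.
\]
The same applies to $B$. As $r\to1$, the defects of the pair $Y_rBY_r\leq Y_rAY_r$ converge strongly to those of $B\leq A$, by Lemma~\ref{lem:poly}. The Hilbert--Schmidt norm is strongly lower semicontinuous, so we may assume that $A$ and $B$ have finite trace.

Taking adjoints in the definition of subinvariance gives
\begin{equation}\label{eq:right}
 \tn{\gamma(X)B^{1/2}}\leq\tn{XB^{1/2}},\qquad X\in\cD.
\end{equation}
Fix $\kappa>0$ and consider the quadratic functional
\[
 q(X)=\tn{A^{1/2}X}^2+\kappa\tn{(1-X)B^{1/2}}^2,\qquad X\in\cD.
\]
We have $1-\gamma(X)=\gamma(1-X)+p$, and these two summands have orthogonal ranges. Therefore
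\begin{equation}\label{eq:monotone}
 q(\gamma(X))\leq q(X)+\kappa\mu(B).
\end{equation}

Let $\mathbf A$ be left multiplication by $A$, and $\mathbf B$ right multiplication by $B$, on $L^2(\cD)$. For $\varepsilon>0$ put
\[
 X_{\kappa,\varepsilon}=\kappa(\mathbf A+\kappa\mathbf B+\varepsilon)^{-1}B=\kappa\int_0^\infty e^{-\varepsilon t}e^{-tA}Be^{-\kappa tB}\,dt\in\cD\cap L^2(\cD).
\]
It solves $AX+\kappa(X-1)B+\varepsilon X=0$, so it minimizes $q(X)+\varepsilon\tn{X}^2$ on $\cD\cap L^2(\cD)$. Since $A$ and $B$ have finite trace, $q$ has the same infimum on $\cD\cap L^2(\cD)$ as on $\cD$. Thus $q(X_{\kappa,\varepsilon})\to\inf_\cD q$ as $\varepsilon\to0$. The parallelogram law gives
\[
 \kappa\tn{(Y-X)B^{1/2}}^2\leq2q(X)+2q(Y)-4\inf\nolimits_\cD q,\qquad X,Y\in\cD.
\]
Together with \eqref{eq:monotone}, this yields
\begin{equation}\label{eq:almostfixed}
 \limsup_{\varepsilon\to0}\tn{(\gamma(X_{\kappa,\varepsilon})-X_{\kappa,\varepsilon})B^{1/2}}^2\leq2\mu(B).
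\end{equation}

Because $B\leq A$, the vector $B^{1/2}\in L^2(\cD)$ is orthogonal to the kernels of $\mathbf A$ and $\mathbf B$. Put $\mathbf s=\log\mathbf A-\log\mathbf B$ on the complement of these kernels. By functional calculus,
\[
 X_{\kappa,\varepsilon}B^{1/2}=\kappa\mathbf B(\mathbf A+\kappa\mathbf B+\varepsilon)^{-1}B^{1/2}\longrightarrow F(\mathbf s-\log\kappa)B^{1/2}
\]
in $L^2(\cD)$, whereas $W_aB^{1/2}=\big(F(\mathbf s-a-1)-F(\mathbf s-a)\big)B^{1/2}$. Apply \eqref{eq:almostfixed} with $\kappa=e^{a+1}$ and $\kappa=e^a$, and use \eqref{eq:right} to pass to the limit. We get
\[
 \tn{(W_a-\gamma(W_a))B^{1/2}}\leq2\sqrt{2\mu(B)}.
\]
Finally $Z_a(A,B,L(\zeta))=L(\zeta)^*(W_a-\gamma(W_a))B^{1/2}$, so the claim follows from \eqref{eq:cutoff}.
\end{proof}

\section{Life without defects: factorization}

We now work in an arbitrary representation of $\cT$, and draw the consequence of having no defects.

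\begin{prop}\label{prop:factor}
Let $\cT$ act unitally on a Hilbert space $\cH$. For $1\leq j\leq n$, let $b_j,H_j\in B(\cH)$ commute with $\lambda(\bR)$ and satisfy \eqref{eq:hankel}. Put $O=\sum_jH_j^*H_j$, and define operators on $\cH^n$ by
\begin{equation}\label{eq:AB}
 B=O\otimes1_n,\qquad A=B+[H_i^*H_j]_{i,j}.
\end{equation}
Suppose that $Z_a(A,B,L(\zeta))=0$ for all $a\in\bR$ and $\zeta\in\fh_0$. Then for any contractions $b^{(1)},\dots,b^{(r)}$ in $\Span\{b_1,\dots,b_n\}$, there is a sesquilinear map $\Phi\colon\cT_0\times\cT_0\to B(\cH)$ with
\[
 [T,b^{(k)}]^*[T,b^{(k)}]\leq\Phi(T,T)\leq8\|T\|^2,\qquad T\in\cT_0,\ 1\leq k\leq r.
\]
\end{prop}

\begin{proof}
Let $\cH_0$ be the closure of the range of $O$. By \eqref{eq:hankel}, $L(\zeta)^*OL(\zeta)\leq\|S\zeta\|^2O$. So $\cH_0$ is invariant under every $L(\zeta)^*$, as well as under $\lambda(\bR)$. Since $B\leq A\leq(n+1)B$, both $A$ and $B$ have support $\cH_0^n$, and we restrict them to it. Let $\cA\subseteq B(\cH_0)$ be the von Neumann algebra generated by the operators $O^{it}yO^{-it}$, where $t\in\bR$ and $y$ is the restriction to $\cH_0$ of some $L(\zeta)^*$ or $\lambda(s)$. Put $\alpha_t=\Ad O^{it}|_\cA$.

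\medskip\noindent\textbf{Claim 1:} \emph{$A^{it}(y\otimes1)A^{-it}=\alpha_t(y)\otimes1$ for all $y\in\cA$.}
The function $t\mapsto g(t)[L(\zeta)^*,A^{it}B^{-it}]B^{1/2}$ has Fourier transform zero. As $g\neq0$ almost everywhere, strong continuity shows that $A^{it}B^{-it}$ commutes with $L(\zeta)^*|_{\cH_0}\otimes1$ for every $t$. It also commutes with $\lambda(s)$. So $\Ad A^{it}$ and $\Ad B^{it}$ agree on these operators for all $t$. By the group law they agree on their translates under $\alpha$, and hence on $\cA\otimes1$.

\medskip\noindent\textbf{Claim 2:} \emph{There are an injective $G\in\cA_+$ and operators $c_{ij}\in\cA'$ with $H_i^*H_j|_{\cH_0}=Gc_{ij}$.}
We use the Borchers--Arveson theorem \cite[Theorem 3.2.46]{BR87}: if a one-parameter automorphism group of a von Neumann algebra is implemented by a unitary group with semibounded generator, then it is implemented by such a group inside the algebra. Since $-\log O$ is bounded below, there is a bounded injective $G\in\cA_+$ with $\alpha_t=\Ad G^{it}$.

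Dividing $G$ by the least central element of $\cA$ which dominates it does not change $\Ad G^{it}$. So we may assume that this least central element is $1$. Then $1_{(1-\varepsilon,1]}(G)$ has central support $1$ for every $\varepsilon>0$, since a central projection $e$ orthogonal to it satisfies $G\leq1-\varepsilon e$.

By Claim 1 and $\alpha_t(G)=G$, the operators $A$ and $G\otimes1$ commute. Let $c$ be the closure of $A(G\otimes1)^{-1}$. By Claim 1 again, $c$ is affiliated with $(\cA\otimes1)'$. Each nonzero spectral projection of $c$ therefore has nonzero product with $1_{(1-\varepsilon,1]}(G)\otimes1$, which forces $\|c\|\leq\|A\|$. Thus $A\in(G\otimes1)M_n(\cA')$. The same argument applies to $B$, and we subtract.

\medskip
The compression to $\cH_0$ of each monomial \eqref{eq:monomial} lies in $\cA$. So for a unitary $c\in\cA'$, the formula $T\eta\mapsto Tc\eta$ (for $T\in\cT_0$, $\eta\in\cH_0$) defines a unitary on the closed span of $\cT_0\cH_0$. Extending linearly in $c$, and by zero on the orthogonal complement, we regard $\cA'$ as an algebra of operators on $\cH$. It commutes with $\cT$, and with $G$ extended by zero on $\cH_0^\perp$.

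Write $b^{(k)}=\sum_j\beta_{kj}b_j$, and put $H^{(k)}=\sum_j\beta_{kj}H_j$. All $H_j$ vanish on $\cH_0^\perp$, so Claim 2 gives
\[
 (H^{(k)})^*H^{(k)}=Gc_k,\qquad c_k=\sum_{i,j}\overline{\beta_{ki}}\beta_{kj}c_{ij}\in\cA'.
\]
Each $c_k$ is positive, because $G$ is injective on $\cH_0$ and commutes with it.

\medskip\noindent\textbf{Claim 3:} \emph{For $T,T'\in\cT_0$ there is $\Psi(T,T')\in\Span(\cT_0G\cT_0)$ such that $[T',b^{(k)}]^*[T,b^{(k)}]=\Psi(T,T')c_k$ for all $k$.}
By the Leibniz rule and \eqref{eq:hankel}, $[T,b^{(k)}]$ is a finite sum of terms $XH^{(k)}Y$, with $X,Y\in\cT_0$ independent of $k$. Also $L(\zeta)^*H^{(k)}=H^{(k)}L(S\zeta)$ and $(H^{(k)})^*L(\zeta)=L(S\zeta)^*(H^{(k)})^*$. So for a monomial $X$ as in \eqref{eq:monomial}, there are $X',Y'\in\cT_0$ independent of $k$ with
\[
 (H^{(k)})^*XH^{(k)}=X'(H^{(k)})^*H^{(k)}Y'=X'GY'c_k.
\]
This proves the claim.

\medskip
Choose an integer $d\geq1$ with $r^{1/d}\leq2$, and put
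\[
 c=\Big(\sum_kc_k^d\Big)^{1/d},\qquad\Phi(T,T')=\Psi(T,T')c.
\]
The support of $c$ is the join of the supports of the $c_k$, and on that subspace $\Psi(T,T')$ is determined by Claim 3. Hence $\Phi$ is sesquilinear. The operator $\Psi=\Psi(T,T)$ commutes with every $c_k$, and $\Psi\sum_kc_k\geq0$. So $\Psi$ is positive on the support of $c$. Operator monotonicity of $s^{1/d}$ gives $c_k\leq c$, whence $\Psi c_k\leq\Psi c$. Finally $\|\Psi c_k\|=\|[T,b^{(k)}]\|^2\leq4\|T\|^2$ and $(\Psi c)^d=\sum_k(\Psi c_k)^d$. Thus $\|\Psi c\|\leq4r^{1/d}\|T\|^2\leq8\|T\|^2$.
\end{proof}

\section{Domination in ultrapowers}

In this section we prove Theorem~\ref{thm:domination}, and we keep its notation.

\subsection{Two right actions}

We have to follow both $b$ and $\gamma(b)$ through a limit. For this purpose put
\[
 \cL^+=\cL\oplus(1-p)\cL=L^2(\bR)\otimes\cF^+,\qquad\cF^+=\cF\oplus(\fh\otimes\cF).
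\]
Let $q_0,q_1$ be the projections onto the two summands, and let $\Sigma\colon\cL^+\to\cL$ be the map $(\eta,\eta')\mapsto\eta+\eta'$. Define a unital right action of $\widetilde M$ on $\cL^+$ by $\rho^+(x)=\rho(x)\oplus\gamma(\rho(x))$.

Let $\cC\subseteq\ell^\infty(I,\widetilde M)$ be the $C^*$-algebra generated by $\cC_1$ and the constant families $k(D)$, $k\in C_c(0,\infty)$. Let $\cT_1$ be the $*$-algebra generated by $\cT$ and $B(L^2(\bR))\otimes1$. Consider
\[
 \cY=L^2(\bR)\otimes(\cF^+)_\omega\subseteq(\cL^+)_\omega.
\]
For $x\in M$, the operator $\rho^+(x)$ acts on $\cF^+$ alone, as $Jx^*J\oplus(1_\fh\otimes Jx^*J)$. We have $\gamma(\rho(k(D)))=(1-p)\rho(k(D))$, and in the spectral representation of $D$ the operator $\rho(k(D))$ is the norm-continuous field $s\mapsto k(s\Delta^{-1})$. By Section~\ref{sec:limits}, it follows that $\cY$ is invariant under $\rho^+(\cC)$ and under $\Sigma^*\cT_1\Sigma$. We restrict these operators to $\cY$.

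The subspace $\cK\subseteq q_0\cY$ is invariant under $\rho^+(\cC)$. By Section~\ref{sec:limits} and \eqref{eq:actions}, the generators of $\cC$ act on it through the right action of $\widetilde\cM$. Let $z$ and $z_1$ be the projections onto the closed spans of $\rho^+(\cC)'\cK$ and $\rho^+(\cC_1)'\cK$ respectively, so that $z\leq z_1$. Restriction to $\cK$ is injective on $\rho^+(\cC)''z$ and on $\rho^+(\cC_1)''z_1$. We obtain normal $*$-anti-isomorphisms
\[
 \widehat\rho\colon\widetilde\cM\to\rho^+(\cC)''z,\qquad\widehat\rho_1\colon\cM\to\rho^+(\cC_1)''z_1
\]
which extend the right action on $\cK$. They commute with $q_0$ and $q_1$, and $\widehat\rho_1(x)z=\widehat\rho(x)$ for $x\in\cM$.

\begin{lem}\label{lem:lift}
Let $x\in\widetilde\cM$ with $\|x\|_2<\infty$. Then $\widehat\rho(x)$ is a $*$-strong limit of operators $\rho^+(y)$, where $y=(y_i)_i\in\cC$ satisfies $\|y\|\leq\|x\|$ and $\lim_{i\to\omega}\|y_i\|_2\leq\|x\|_2+1$.
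\end{lem}

\begin{proof}
By Kaplansky's theorem there are $y^\alpha\in\cC$ with $\|y^\alpha\|\leq\|x\|$ and $\rho^+(y^\alpha)\to\widehat\rho(x)$ $*$-strongly. Fix $k\in C_c(0,\infty)$ with $0\leq k\leq1$. Let $\eta_k\in L^2(\bR)\otimes\Omega$ implement the functional $\tau(k(D)^2\,\cdot\,)$ on $L_\varphi(\bR)$. Applying \eqref{eq:vacuum} in $\widetilde M$ and in $\widetilde\cM$, we find
\[
 \lim_{i\to\omega}\|k(D)y_i^\alpha\|_2=\|\rho^+(y^\alpha)\eta_k\|\longrightarrow\|\rho(x)\eta_k\|=\|k(D)x\|_2\leq\|x\|_2.
\]
So $\widehat\rho(k(D)x)=\lim_\alpha\rho^+(k(D)y^\alpha)$ lies in the required closure. Now let $k$ increase to $1$.
\end{proof}

\begin{lem}\label{lem:average}
There is a unital completely positive map $E\colon B(\cY)\to B(\cY)$, whose range commutes with $\widehat\rho_1(Q)$, which is the pointwise strong limit of a net of convex combinations
\[
 E_\nu(X)=\sum_{l=1}^{d(\nu)}t_l^\nu\,\rho^+(v_l^\nu)^*X\rho^+(v_l^\nu),\qquad v_l^\nu\in\cU(\cC_1).
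\]
\end{lem}

\begin{proof}
The algebra $\widehat\rho_1(Q)+\bC(1-z_1)\leq\rho^+(\cC_1)''$ is amenable with separable predual. So it is generated by an increasing sequence of finite-dimensional subalgebras \cite{Co76,Ta03}. Let $E$ be a pointwise weak cluster point of the averages over their unitary groups. By Kaplansky's theorem, each unitary of $\rho^+(\cC_1)''$ is a $*$-strong limit of unitaries from $\rho^+(\cU(\cC_1))$. Hence $E$ is in the pointwise weak closure of the convex set of maps of the displayed form. By the Hahn--Banach theorem, it is in the pointwise strong closure.
\end{proof}

For $T\in\cT$, let $E_0(T)$ be the compression of $E(\Sigma^*T\Sigma)$ to $\cK$. This defines a completely positive map. If $T\in\cS$, then $q_0\Sigma^*T\Sigma q_0=T\oplus0$ commutes with $\rho^+(\cC_1)$. So $E_0$ restricts to the left action on $\cS$, and in particular it is unital.

\subsection{The defects vanish}

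\begin{proof}[Proof of Theorem~\ref{thm:domination}]
Let $\cX$ be the linear span of the elements $wk(D_\psi)$ with $w\in\cN_\cM(Q)$ and $k\in C_c(0,\infty)$. The group $\cN_\cM(Q)$ is $\sigma^\psi$-invariant, so the elements $w\lambda_\psi(t)$ span a weakly dense $*$-subalgebra of $\widetilde P$. Using Kaplansky's theorem and then multiplying on the right by $k(D_\psi)$, we see that the contractions in $\cX$ are $*$-strongly dense in the unit ball of $\widetilde P$. Moreover, the sesquilinear maps with $0\leq\Theta(T,T)\leq18\|T\|^2$ form a compact set in the pointwise weak topology. It is therefore enough to find $\Theta$ for finitely many contractions $x^{(1)},\dots,x^{(r)}\in\cX$. Fix these, and write them as linear combinations of
\[
 x_j=w_jk_j(D_\psi),\qquad1\leq j\leq n.
\]

\medskip\noindent\textbf{Step 1: a representation of $\cT$.}
After passing to a product of directed sets, we may assume that the net in Lemma~\ref{lem:average} also indexes families $x_j^\nu\in\cC$ which approximate $x_j$ as in Lemma~\ref{lem:lift}. For each $\nu$ and each $i\in I$, define
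\[
 V^{\nu,i}\colon\cL^+\to\cL^{d(\nu)},\qquad V^{\nu,i}\eta=\Big(\sqrt{t_l^\nu}\,\Sigma\rho^+(v_{l,i}^\nu)\eta\Big)_l,
\]
and $b_j^{\nu,i}=V^{\nu,i}q_0\rho^+(x_{j,i}^\nu)(V^{\nu,i})^*$. The $(l,l')$ entry of $b_j^{\nu,i}$ is $\sqrt{t_l^\nu t_{l'}^\nu}\,\rho\big((v_{l',i}^\nu)^*x_{j,i}^\nu v_{l,i}^\nu\big)$. Since $\gamma$ is a homomorphism, the Hankel operator of $b_j^{\nu,i}$ is
\[
 H_j^{\nu,i}=V^{\nu,i}(q_0-q_1)\rho^+(x_{j,i}^\nu)(V^{\nu,i})^*.
\]
Form $B^{\nu,i}\leq A^{\nu,i}$ from these Hankel operators as in \eqref{eq:AB}. Apply Lemma~\ref{lem:hankel} to each $b_j^{\nu,i}\otimes1_n$, and to the matrix whose only nonzero row is $(b_1^{\nu,i},\dots,b_n^{\nu,i})$. It shows that $A^{\nu,i}$ and $B^{\nu,i}$ are subinvariant, with
\begin{equation}\label{eq:mass}
 \mu(B^{\nu,i})\leq\mu(A^{\nu,i})=(n+1)\sum_j\|x_{j,i}^\nu\|_2^2.
\end{equation}
Note that $d(\nu)$ does not appear on the right.

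Now take Hilbert space ultraproducts, first along $\omega$ and then along a cofinal ultrafilter in $\nu$. Denote the resulting operators by $V$, $b_j$ and $H_j$. The algebra $\cT_1$ acts diagonally on the ultraproduct of the spaces $\cL^{d(\nu)}$. We regard $\cY$ as a subspace of the domain of $V$, consisting of vectors which are constant in $\nu$. Because $E_\nu\to E$ pointwise \emph{strongly},
\begin{equation}\label{eq:dilation}
 V^*TV\eta=E(\Sigma^*T\Sigma)\eta,\qquad T\in\cT_1,\ \eta\in\cY.
\end{equation}
Let $\cH$ be the closed span of $\cT_1Vz_1\cY$. The range of $E$ commutes with $z_1=\widehat\rho_1(1)$, so $V^*\cH\subseteq z_1\cY$. As $\rho^+(x_j^\nu)\to\widehat\rho(x_j)$ $*$-strongly on $\cY$, we get
\begin{equation}\label{eq:limit}
 b_j=Vq_0\widehat\rho(x_j)V^*,\qquad H_j=V(q_0-q_1)\widehat\rho(x_j)V^*\qquad\text{on }\cH,
\end{equation}
and likewise for the adjoints. Thus $\cH$ reduces $b_j$ and $H_j$, and we restrict everything to $\cH$. These operators commute with $\lambda(\bR)$ and satisfy \eqref{eq:hankel}. Define $A$ and $B$ on $\cH^n$ by \eqref{eq:AB}.

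Fix $a\in\bR$ and $\zeta\in\fh_0$, and let $Z=Z_a(A,B,L(\zeta))$. By Lemma~\ref{lem:poly}, $Z$ is the restriction of the ultraproduct of the operators $Z_a(A^{\nu,i},B^{\nu,i},L(\zeta))$. A uniform Hilbert--Schmidt bound passes to ultraproducts. So Proposition~\ref{prop:defect} and \eqref{eq:mass} show that $Ze_f$ is compact for every admissible $f$.

\medskip\noindent\textbf{Step 2: $Z=0$.}
For $u\in\cU(Q)$ define
\[
 R(u)TV\eta=TV\widehat\rho_1(u)\eta,\qquad T\in\cT_1,\ \eta\in z_1\cY.
\]
By \eqref{eq:dilation} and Lemma~\ref{lem:average}, this is a well-defined unitary on $\cH$. It commutes with $\cT_1$, and $V^*R(u)=\widehat\rho_1(u)V^*$ on $\cH$. If $u_m\to0$ weakly, then $R(u_m)\to0$ weakly, because $\widehat\rho_1$ is normal.

Let $(u_m)$ be any centralizing sequence of unitaries in $Q$, and put $u_m^j=w_ju_mw_j^*$. By \eqref{eq:limit},
\[
 R(u_m)H_j-H_jR(u_m^j)=V(q_0-q_1)\,\widehat\rho\big(w_j[k_j(D_\psi),u_m]\big)V^*.
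\]
This tends to zero $*$-strongly by Lemma~\ref{lem:central}. Applying the same to $(u_m^*)$ and taking adjoints, we also get $H_j^*R(u_m)-R(u_m^j)H_j^*\to0$ strongly. Hence
\begin{equation}\label{eq:twist}
 H_i^*H_jR(u_m^j)-R(u_m^i)H_i^*H_j\longrightarrow0\quad\text{strongly}.
\end{equation}
As $(u_m)$ runs through all centralizing sequences of unitaries, so does $(u_m^j)$. The case $i=j$ of \eqref{eq:twist} therefore shows that $[O,R(u_m)]\to0$ strongly for every such sequence, where $O=\sum_jH_j^*H_j$.

Now take $(u_m)$ weakly null, as in Lemma~\ref{lem:central}, and put $R_m=\bigoplus_jR(u_m^j)$. These unitaries on $\cH^n$ tend weakly to zero. The operators $X$ with $[X,R_m]\to0$ strongly form a norm-closed algebra. We have just shown that it contains $A$, $B$ and $\cT_1$, so it contains $Ze_f$ by Lemma~\ref{lem:poly}. Since $Ze_f$ is compact,
\[
 \|Ze_f\eta\|=\lim_m\|R_mZe_f\eta\|=\lim_m\|Ze_fR_m\eta\|=0,\qquad\eta\in\cH^n.
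\]
The operators $V^{\nu,i}$ act trivially on the tensor factor $L^2(\bR)$. By Section~\ref{sec:limits}, $\cH$ is thus contained in the tensor product of $L^2(\bR)$ with the ultraproduct of the spaces $\cF^{d(\nu)}$. So $\sum_fe_f=1$ on $\cH$ when $f$ runs through an orthonormal basis of admissible vectors. Therefore $Z=0$.

\medskip\noindent\textbf{Step 3: the estimate.}
The operators $b^{(k)}=Vq_0\widehat\rho(x^{(k)})V^*$ on $\cH$ lie in the span of the $b_j$. They are contractions, because $q_0V^*Vq_0=q_0$. By Step 2, Proposition~\ref{prop:factor} applies and gives a map $\Phi$. The isometry $V_0=V|_\cK\colon\cK\to\cH$ satisfies $V_0^*TV_0=E_0(T)$ and $b^{(k)}V_0=V_0\rho(x^{(k)})$. So for $\eta\in\cK$ and $T\in\cT_0$,
\[
 \|TV_0\rho(x^{(k)})\eta\|^2=\|Tb^{(k)}V_0\eta\|^2\leq2\|TV_0\eta\|^2+2\|[T,b^{(k)}]V_0\eta\|^2.
\]
Thus $\Theta(T,T')=2V_0^*\big(T'^*T+\Phi(T,T')\big)V_0$ is as required.
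\end{proof}

\section{Proof of the main result}

We first treat ordinary normalizers. One point needs care: the core of $N$ has one copy inside $\widetilde M$ and another inside $\widetilde P$, and they need not coincide. We will average over the cocycle which relates them.

\begin{thm}\label{thm:normalizer}
The algebra $M=\Gamma(U)''$ is ultrastrongly solid.
\end{thm}

\begin{proof}
Let $Q\leq\cM$ be diffuse, amenable and $\sigma^\psi$-invariant, where $\psi$ is a faithful normal state on $\cM$. Let $N\leq\cN_\cM(Q)''\cap M$ be $\sigma^\chi$-invariant, where $\chi$ is a faithful normal state on $M$.

\medskip\noindent\textbf{Step 1: separability.}
The algebra $N$ is the directed union of its countably generated $\sigma^\chi$-invariant subalgebras, and amenability passes to directed unions. So we may assume that $N$ is countably generated. Since $\cM$ is $\sigma$-finite, $N\subseteq\mathcal G''$ for a countable subgroup $\mathcal G\subseteq\cN_\cM(Q)$. The algebra $Q$ has a faithful normal state with diffuse centralizer (\cite[Theorem 11.1]{HS90}, \cite[Lemma 2.1]{HU16}). Hence it has a countably generated diffuse abelian subalgebra with expectation. The smallest von Neumann algebra containing this one and invariant under $\Ad\mathcal G$ and $\sigma^\psi$ has separable predual. It is with expectation in $Q$, so it is amenable, and it is diffuse by \cite[Lemma 1.4]{HJKEN}. We replace $Q$ by this algebra. Put $P=\cN_\cM(Q)''$, which still contains $N$, and let $E_0$ and $\Theta$ be given by Theorem~\ref{thm:domination}.

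\medskip\noindent\textbf{Step 2: a dominated family of functionals.}
Extend $\chi$ to $\cM$ by composing with $\cE_M$. Then $\widetilde N=N\vee\lambda_\chi(\bR)''$ lies in $\widetilde M$. Let $\chi'=\chi\circ\cE_P$, where $\cE_P$ is the $\psi$-preserving expectation onto $P$. Both $\chi'$ and $\psi$ factor through $\cE_P$, so $\lambda_{\chi'}(t)\in\widetilde P$. If $\cE_N$ is the $\chi$-preserving expectation onto $N$, then $\cE_N\circ\cE_P$ preserves $\chi'$. So $N$ is $\sigma^{\chi'}$-invariant, and $\chi'|_N=\chi|_N$. Consequently the unitaries $c_t=\lambda_\chi(t)\lambda_{\chi'}(t)^*$ commute with $N$, and
\begin{equation}\label{eq:cocycle}
 \lambda_\chi(s)y\,c_t=c_{t+s}\,\lambda_{\chi'}(s)y,\qquad y\in N,\ s,t\in\bR.
\end{equation}

Identify $\cK$ with $L^2(\widetilde\cM,\tau)$, and fix a nonzero projection $e\in\lambda_\chi(\bR)''$ of finite trace. For $a\in\widetilde N$ and $m\geq1$, define $\xi_m(a)\in L^2(\bR;\cK)$ by
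\[
 \xi_m(a)(t)=m^{-1/2}1_{[0,m]}(t)\,eac_t.
\]
Note that $\|\xi_m(a)\|=\|ea\|_2$. Taking limits along a free ultrafilter on $\bN$, put
\[
 \theta_a(T)=\lim_m\langle(1\otimes E_0(T))\xi_m(a),\xi_m(a)\rangle,\qquad
 \beta(T)^2=\lim_m\langle(1\otimes\Theta(T,T))\xi_m(1),\xi_m(1)\rangle.
\]
Then $\theta_a$ is a positive functional on $\cT$, and $\beta$ extends to a bounded Hilbertian seminorm on $\cT$. We claim that
\begin{equation}\label{eq:dominated}
 \theta_a(T^*T)\leq\beta(T)^2\qquad\text{for all }T\in\cT\text{ and all contractions }a\in\widetilde N.
\end{equation}
By Kaplansky's theorem we may assume that $T\in\cT_0$ and $a=\sum_j\lambda_\chi(s_j)y_j$, a finite sum with $y_j\in N$. Define $Y$ on $L^2(\bR;\cK)$ by
\[
 (Y\xi)(t)=\sum_j\rho(\lambda_{\chi'}(s_j)y_j)\,\xi(t+s_j).
\]
By \eqref{eq:cocycle}, $\|\xi_m(a)-Y\xi_m(1)\|\to0$. The Fourier transform in $t$ turns $Y$ into the field $r\mapsto\rho(a_r)$, where $a_r=\sum_j\exp(irs_j)\lambda_{\chi'}(s_j)y_j\in\widetilde P$. The element $a_r$ is obtained from $a$ by the dual action followed by the isomorphism between the two copies of the core of $N$. So it is a contraction. Theorem~\ref{thm:domination} now gives $Y^*(1\otimes E_0(T^*T))Y\leq1\otimes\Theta(T,T)$, which proves \eqref{eq:dominated}.

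By the noncommutative little Grothendieck inequality \cite{Pi78,Ha85}, there are positive functionals $h_1,h_2$ on $\cT$ with $\beta(T)^2\leq h_1(T^*T)+h_2(TT^*)$. Taking $T$ self-adjoint in \eqref{eq:dominated}, we get $\theta_a\leq h_1+h_2$ for every contraction $a\in\widetilde N$.

\medskip\noindent\textbf{Step 3: a fixed point.}
Since $\cS$ is weakly dense in $\widetilde M$, the latter is a direct summand of $\cS^{**}\subseteq\cT^{**}$. Let $\iota\colon\widetilde M\to\cT^{**}$ be the corresponding normal, possibly nonunital, embedding. We view functionals on $\cT$ as normal functionals on $\cT^{**}$.

Let $v\in\cU(e\widetilde Ne)$. We have $\xi_m(v)=v\xi_m(1)$, the map $E_0$ is $\cS$-bimodular, and $\|y\xi_m(1)\|=\|ye\|_2$ for all $y\in\widetilde M$ and all $m$. Approximating $\iota(v)$ strongly by a bounded net in $\cS$, we conclude that
\[
 \theta_v=\theta_1(\iota(v)^*\,\cdot\,\iota(v)).
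\]
Also $\theta_v(y)=\tau(eye)$ for $y\in\cS$. Hence $\theta_v$ is supported by $\iota(e)$, and $\theta_v\circ\iota=\tau$ on $e\widetilde Ne$.

The norm-closed convex hull of the $\theta_v$ lies in the order interval $[0,h_1+h_2]$, so it is weakly compact in $\cT^*$. The group $\cU(e\widetilde Ne)$ acts on it by affine isometries. The Ryll-Nardzewski theorem provides a fixed point $\theta$. This is an $\iota(e\widetilde Ne)$-central positive functional on $\iota(e)\cT^{**}\iota(e)$, with $\theta\circ\iota=\tau$ on $e\widetilde Ne$. It therefore defines a conditional expectation of $\iota(e)\cT^{**}\iota(e)$ onto $\iota(e\widetilde Ne)$. As $\cT$ is nuclear, $\cT^{**}$ is injective, and so $e\widetilde Ne$ is amenable.

Letting $e$ increase to $1$, we see that $\widetilde N$ is amenable. Finally $N$ is the fixed point algebra of the dual action of the amenable group $\bR$ on $\widetilde N$, so $N$ is amenable.
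\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Adding a nontrivial summand to $U$ embeds $M$ with expectation in a free Araki--Woods factor of type $\mathrm{III}$, and the inclusion of the ultrapowers is then with expectation as well. So we may assume that $M$ is of type $\mathrm{III}$. Then $M\ovt B(\ell^2)\cong M$ is ultrastrongly solid by Theorem~\ref{thm:normalizer}, and its ultrapower is $M^\omega\ovt B(\ell^2)$. By \cite[Lemma 3.4]{BHV18},
\[
 s\cN_{M^\omega}(Q)''\ovt B(\ell^2)=\cN_{M^\omega\ovt B(\ell^2)}\big(Q\ovt B(\ell^2)\big)''.
\]
Thus $N\ovt B(\ell^2)$ is amenable, and so is $N$.
\end{proof}

\section{Applications and limitations}

Theorem~\ref{thm:main} contains the strong solidity theorem of \cite{BHV18}. By \cite[Proposition 5.5]{HJKEN} it also contains the ultrasolidity theorem of \cite{HR15}. In addition, it applies to the algebras between $M$ and its ultrapower.

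\begin{cor}
Let $M=\Gamma(U)''$ with $\dim U\geq2$, and let $M\leq P\leq M^\omega$ with $P$ with expectation in $M^\omega$. Then no diffuse amenable subalgebra with expectation in $P$ is regular in $P$. In particular, $P$ has no Cartan subalgebra.
\end{cor}

\begin{proof}
Otherwise Theorem~\ref{thm:main}, with $N=M$, would make $M$ amenable. For the last assertion, $P$ is diffuse because it contains $M$ with expectation. So its maximal abelian subalgebras are diffuse.
\end{proof}

We close by showing that anticoarse spaces cannot replace normalizers in Theorem~\ref{thm:main}. Let $Q\leq M^\omega$ be $\sigma^{\varphi^\omega}$-invariant, with core $\widetilde Q$. The \emph{dynamical anticoarse space} of $Q$, defined in \cite{HJKEN}, consists of the $\eta\in L^2(M^\omega)$ such that every bounded $\widetilde Q$-bimodular map $\cK\to L^2(\widetilde Q)\otimes L^2(\widetilde Q)$ vanishes on $L^2(\bR)\otimes\eta$. The spectral argument below is the one in \cite[Proposition 6.1]{HJKEN}.

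\begin{prop}\label{prop:anticoarse}
Suppose that the singular part $U_s$ of $U$ has dimension at least two, and let $\omega$ be a free ultrafilter on $\bN$. There is a diffuse abelian subalgebra $Q$ of the centralizer of $\varphi^\omega$ whose dynamical anticoarse space contains a $\sigma^\varphi$-invariant generating set of the nonamenable factor $\Gamma(U_s)''\leq M$. Consequently, the core of $M$ does not have amenable Pinsker algebras.
\end{prop}

\begin{proof}
If $M$ is of type $\mathrm{III}_1$, then the centralizer of $\varphi^\omega$ is a $\mathrm{II}_1$ factor \cite[Section 4]{AH14}. Otherwise $U$ is periodic or trivial, and already the centralizer of $\varphi$ is a $\mathrm{II}_1$ factor \cite{Sh97}. In either case we may choose a diffuse abelian $Q$ in the centralizer of $\varphi^\omega$.

Let $\fh_s\subseteq\fh$ be the singular spectral subspace of $\log\Delta$. By \eqref{eq:actions}, conjugation by $\lambda(t)$ acts on $L^2(\bR)\otimes\fh_s$ as $1\otimes\Delta^{it}$, which has singular spectrum. On $L^2(\widetilde Q)\otimes L^2(\widetilde Q)$ it acts as a multiple of the regular representation. So every bimodular map vanishes on $L^2(\bR)\otimes\fh_s$. Hence the generators $\ell(\zeta)+\ell(S\zeta)^*$ of $\Gamma(U_s)''$, with $\zeta\in\fh_0\cap\fh_s$, lie in the dynamical anticoarse space. If the core had amenable Pinsker algebras, the second main theorem of \cite{HJKEN} would force them to generate an amenable algebra.
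\end{proof}

\end{document}
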